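\documentclass[prb,twocolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{A stable Haldane phase and the absence of a rung-singlet phase\\ in a frustrated spin-1/2 ladder in a transverse field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study analytically the fully frustrated spin-1/2 ladder with inter-rung anisotropy $\alpha$ in a transverse field $h$. A recent density-matrix renormalization group study reported six phases, among them a rung-singlet phase and a Haldane-like regime whose survival in the thermodynamic limit was left unresolved. We prove that the rung-singlet phase is absent from the infinite ladder, and that the Haldane regime is a true phase occupying an open region of the $(\alpha,h)$ plane. Throughout this region the ground state is gapped, a partial-reflection order parameter is negative, and the entanglement spectrum between rungs is evenly degenerate, so that $S_{\rm leg}\ge\ln2$. The field destroys the reflection positivity behind the recent proof of the Haldane gap. We overcome this with a general stability criterion: the gap of a spin chain with a unique translation-invariant ground state survives every weak finite-range perturbation. We do not determine the boundaries of the Haldane phase.
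\end{abstract}

\maketitle

\section{Introduction}

Haldane's prediction of a gap in integer-spin antiferromagnetic chains~\cite{Haldane} has shaped four decades of low-dimensional magnetism. It led to solvable valence-bond models~\cite{AKLT} and later to symmetry-protected topological order. In particular, Pollmann \emph{et al.}~\cite{PTBO} showed within matrix product states that bond inversion alone protects a degenerate entanglement spectrum, even in a magnetic field.

Frustrated two-leg ladders realize this physics with spins 1/2. When the leg and diagonal couplings are equal, the total spin of every rung is conserved, and a product of rung singlets competes with an effective spin-1 chain~\cite{Gelfand,HMT}. Ghannadan \emph{et al.}~\cite{source} recently added an exchange anisotropy $\alpha$ and a transverse field $h$. Using the density-matrix renormalization group (DMRG), they identified six phases. They placed a rung-singlet phase at $\alpha,|h|\lesssim0.5$. They called the region around $(\alpha,h)=(1,0)$ only Haldane-like, since their data could not establish its thermodynamic extent.

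The rigorous theory has advanced since then. A computer-assisted proof of the Haldane gap was given by OpenAI~\cite{OpenAI} and sharpened by Lu~\cite{Lu}. Tasaki proved that the translation-invariant ground state is unique~\cite{TasakiU} and has a nontrivial on-site index~\cite{TasakiI}. The gap is also known in narrow windows of single-ion anisotropy~\cite{TasakiU,RS}, and Ref.~\cite{TasakiU} notes that weak exchange anisotropy can be treated likewise. These gap proofs rest on reflection positivity, which a uniform field violates. The field also breaks the symmetry that defines the on-site index. The standard stability theorems~\cite{Yarotsky,BHM,MZ} do not help, because they require a frustration-free starting point.

In this work, we prove that the Haldane regime is an open topological phase extending to $\alpha\ne1$ and $h\ne0$, and that the rung-singlet phase does not exist. The main tool is a stability criterion for frustrated chains. Its last step is the relative-bound strategy of Refs.~\cite{BHM,MZ}, and its averaging over blocks recalls Knabe's argument~\cite{Knabe}. Cutting a gapped chain by almost local operations is familiar from work on short-range entanglement~\cite{Hastings,KSY,DFC}. A very recent preprint~\cite{recent}, which we know only by its title, also concerns gap stability in spin chains and may overlap with the general criterion.

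Section~\ref{model} defines the model and states the results taken from the literature. Section~\ref{results} states our findings, proves the criterion, and applies it to the individual phases. Section~\ref{concl} lists what remains open.

\section{Model and method}\label{model}

Let $\boldsymbol T_j=\boldsymbol\sigma_{1,j}+\boldsymbol\sigma_{2,j}$ be the sum of the two spin-1/2 operators on rung $j$. The projector on the rung triplet is $t_j=\boldsymbol\sigma_{1,j}\cdot\boldsymbol\sigma_{2,j}+\frac34$. Up to a constant, the Hamiltonian of Ref.~\cite{source}, with $J=-1$ and no pinning field, is
\begin{align}
H=\sum_j\big[&\,t_j+\alpha(T^x_jT^x_{j+1}+T^y_jT^y_{j+1})\nonumber\\
&+T^z_jT^z_{j+1}-hT^x_j\big],\qquad\alpha\ge0. \label{H}
\end{align}
Every $t_j$ is conserved. The product of rung singlets has zero energy, and the all-triplet sector is a spin-1 chain. Unless stated otherwise, the system is a ring with an even number $L=N/2$ of rungs.

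We characterize the infinite ladder by three quantities. The first is $C_{\rm rung}=\langle t_j\rangle-\frac34$. The second is $S_{\rm leg}=-\Tr\rho\ln\rho$, where $\rho$ is the density operator of the half-line $j\ge1$. The third is the order parameter of Pollmann and Turner~\cite{PT},
\begin{equation}
Z=\lim_{n\to\infty}\langle R_n\rangle ,
\end{equation}
where $R_n$ reverses the order of the rungs in $I_n=[-n+1,n]$.

For any translation-invariant nearest-neighbor chain $H=\sum_jb_j$ with finite-dimensional sites, we consider two conditions.

(G) On all sufficiently large even rings, the ground state is unique and the gap is at least $\gamma>0$.

(U) Exactly one translation-invariant state $\omega$ of the infinite chain attains the minimal energy per site $e_0$.

Condition (U) is equivalent to uniqueness of the translation-invariant ground state~\cite{BKR}. The ground energy of a ring is always $Le_0+O(1)$, as follows by restricting a minimizer to $L$ sites and by tiling the line with ring states. Under (G) and (U), the ring ground states therefore converge locally to $\omega$, which inherits the gap $\gamma$ in its Gelfand--Naimark--Segal (GNS) representation. We write $\mathcal G$ for the set of $(\alpha,h)$ at which the ladder satisfies both conditions.

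We use the following known results.

(a) The spin-1 Heisenberg chain satisfies (G)~\cite{OpenAI}, with $\gamma=0.0729$ for even $L\ge36$~\cite{Lu}.

(b) It satisfies (U), and $\omega$ is rotation invariant~\cite{TasakiU}. The unitaries implementing the half-line $\pi$ rotations about $x$ and $z$ anticommute. This is proved in Ref.~\cite{TasakiI} for a state that Ref.~\cite{TasakiU} identifies with $\omega$.

(c) A state with a nondegenerate gapped GNS ground vector is pure and split~\cite{Matsui}. That is, its Hilbert space is $\mathcal K_{\rm L}\otimes\mathcal K_{\rm R}$, and each half-line acts irreducibly on its own factor. On a gapped ring, the entropy of $I_n$ is bounded in terms of the gap, the site dimension and the bond strength. This is the area law~\cite{Hastings} applied to the ring folded into a chain.

(d) The last tool is quasi-adiabatic continuation~\cite{HW,BMNS}. Let $\mathcal A_{j,r}$ be the set of operators supported within distance $r$ of site $j$, and put
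\begin{equation}
\|X\|_{j,q}=\|X\|+\sup_{r\ge0}(1+r)^q\operatorname{dist}(X,\mathcal A_{j,r}).
\end{equation}
Let $H(s)=H+s\sum_jv_j$ have bounded terms of bounded range. Suppose it has a unique ground state $\Omega(s)$ with gap at least $g$ for $0\le s\le s_1\le1$. Choose an even real function $f$ with $\int f=1$ that decays faster than any power and whose Fourier transform vanishes outside $(-g,g)$. With $\tau^s_t(X)=e^{itH(s)}Xe^{-itH(s)}$, define
\begin{align}
\mathcal F_s(X)&=\int dt\,f(t)\,\tau^s_t(X),\nonumber\\
D_j(s)&=\int dt\,f(t)\int_0^tdt'\,\tau^s_{t'}(v_j),
\end{align}
and let $\partial_sU=i\sum_jD_j(s)\,U$ with $U(0)=1$. Then $\mathcal F_s(X)\Omega(s)=\langle X\rangle_s\Omega(s)$, $U(s)\Omega(0)\propto\Omega(s)$, and
\begin{equation}
\partial_s\big[U^\dagger H(s)U\big]=\sum_jU^\dagger\mathcal F_s(v_j)U. \label{flow}
\end{equation}
For every $q$, Lieb--Robinson bounds~\cite{LR,BMNS} give
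\begin{gather}
\|\mathcal F_s(O)\|_{j,q}\le C\|O\|,\qquad \|D_j\|_{j,q}\le C\|v_j\|,\nonumber\\
\|U^\dagger XU\|_{j,q}\le C\|X\|_{j,q}, \label{local}
\end{gather}
where $O$ has fixed range around $j$ and $X$ is arbitrary. Constants $C,C_1,C_2$ never depend on $L$ or on the block lengths used below.

\section{Results}\label{results}

\subsection{Ground-state phase diagram}

We prove three statements. Table~\ref{tab} compares them with the DMRG phase diagram.

\emph{Result 1 (no rung-singlet phase).} Let $\mu=\min\{1,|h|/(2+2\alpha)\}$ and
\begin{equation}
\delta=\max\Big\{\frac{|h|\mu}{2},\ \frac{3\alpha^2}{18+2\alpha^2}\Big\}. \label{delta}
\end{equation}
This is positive unless $\alpha=h=0$. For even $L$, the rung-singlet state lies at least $L\delta$ above the ground state on a ring, and at least $L\delta-1$ above it on an open ladder. On a ring at $h=0$, every state with $k$ singlets lies at least $k\delta$ above the ground state.

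\emph{Result 2 (stability).} Let a chain satisfy (G) and (U), and fix a range $r_0$. There are $\lambda_0>0$ and $L_1$ with the following property. For any Hermitian $v_j\in\mathcal A_{j,r_0}$ with $\|v_j\|\le\lambda_0$, the Hamiltonian $H+\sum_jv_j$ has a unique ground state and a gap of at least $\gamma/2$ on all even rings with $L\ge L_1$. If the perturbation is translation invariant, (U) persists too. In particular, $\mathcal G$ is open.

\emph{Result 3 (Haldane phase).} The point $(1,0)$ belongs to $\mathcal G$, so its connected component $\mathcal H$ contains a disk around it. Everywhere in $\mathcal H$, all nonzero eigenvalues of $\rho$ have even multiplicity, and
\begin{equation}
C_{\rm rung}=\tfrac14,\quad S_{\rm leg}\ge\ln2,\quad Z=-\Tr\rho^2<0. \label{main}
\end{equation}
The polarized half-line $\alpha=1$, $h>4$ lies in a different component of $\mathcal G$, on which $Z>0$.

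\begin{table}[b]
\caption{The phases treated here, numbered as in Ref.~\cite{source}.}\label{tab}
\begin{ruledtabular}
\begin{tabular}{lll}
\# & DMRG~\cite{source} & Infinite ladder\\ \hline
I & Rung singlet & Absent\\
II & Ordered ferro & Open gapped region, $Z>0$\\
III & Haldane-like & Open gapped region, $Z<0$\\
VI & XY-polarized & Contains a N\'eel-ordered curve
\end{tabular}
\end{ruledtabular}
\end{table}

Sections~\ref{ent}--\ref{stab} concern an arbitrary chain obeying (G) and (U). We return to the ladder in Sec.~\ref{phases}.

\subsection{Entanglement across a cut}\label{ent}

We first show that the entanglement across a bond can be rearranged by acting near that bond.

Take two copies of the infinite chain, with GNS Hamiltonian $H_2\ge0$ and ground vector $\Xi=\Omega_\omega\otimes\Omega_\omega$. Let $\mathsf S$ exchange the two copies of $\mathcal K_{\rm R}$, and put $\Psi=\mathsf S\Xi$. Then
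\begin{equation}
p=\langle\Xi|\Psi\rangle=\Tr\rho^2>0 .
\end{equation}
The swap changes only the doubled bond term $b$ across the cut. Set $W=\mathsf Sb\mathsf S-b$. By irreducibility, $\mathsf SH_2\mathsf S=H_2+W$ up to a constant. Conjugating again and using $\mathsf SW\mathsf S=-W$ shows that the constant is zero. Thus $\Psi$ is the unique zero-energy state of $H_2+W$, with gap at least $\gamma$.

Using the filter $f$ with $g=\gamma$, define
\begin{equation}
A=\int dt\,f(t)\,e^{itH_2}e^{-it(H_2+W)} .
\end{equation}
The two gaps give $A\Psi=p\,\Xi$ and $A^\dagger\Xi=p\Psi$. The unitary in the integrand is generated by the time-evolved local operator $W$. By the Lieb--Robinson bound, $A$ is therefore within $\epsilon_n$ of an operator on $I_n$, where $\epsilon_n$ decays faster than any power. The sequence $\epsilon_n$ depends only on $\gamma$ and the bond strength. For every bounded $O$ acting outside $I_n$,
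\begin{equation}
\big|\langle O\rangle_\Psi-\langle O\rangle_\Xi\big|
=\frac{|\langle\Psi|[O,A^\dagger]|\Xi\rangle|}{p}\le\frac{2\epsilon_n}{p}\|O\|. \label{outside}
\end{equation}
Uhlmann's theorem~\cite{Uhlmann} now gives a unitary $u$ on the doubled interval $I_n$ with $\|u\Psi-\Xi\|^2\le2\epsilon_n/p$.

Write $u\mathsf SH_2\mathsf Su^\dagger=H_2+W_n$. The operator $W_n$ is supported on $I_{n+1}$, and $\|W_n\|\le Cn$. Since $(H_2+W_n)u\Psi=0$ and $H_2\Xi=0$, we have $\langle u\Psi|W_n|\Xi\rangle=0$. Hence
\begin{equation}
|\langle W_n\rangle_\Xi|\le Cn\sqrt{2\epsilon_n/p}\longrightarrow0. \label{cheap}
\end{equation}
Swapping the left half-lines gives $u'$ and $W'_n$ in the same way. We fix $n$ so that both expectations are below $\gamma/10$.

Now pass to a large ring. From here until the end of Sec.~\ref{stab}, $\Omega$ is its ground state, $\Xi=\Omega\otimes\Omega$, and the bond terms are shifted so that $\langle b_j\rangle_\Omega=0$. Let $B$ be an interval such that $B$ and its complement each have more than $2n+2$ sites. Let $\mathsf S_B$ swap the copies on $B$, and set $G_B=uu'\mathsf S_B$, with $u$ and $u'$ placed at the two ends of $B$. Then
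\begin{equation}
G_BH_2G_B^\dagger=H_2+W_n+W'_n .
\end{equation}
The ring states converge locally to $\omega$. For large $L$, the expectation of this operator in $\Xi$ is therefore at most $\gamma/4$.

Consider the path $H_2(s)=(1-s)H_2+sG_BH_2G_B^\dagger$. Testing with $\Xi$ shows that its lowest eigenvalue is at most $\gamma/4$. Also $H_2(s)\ge\gamma(1-\varrho_s)$, where $\varrho_s$ is a convex combination of the projectors on $\Xi$ and $G_B\Xi$. The second largest eigenvalue of $\varrho_s$ is at most $\frac12$, so the second eigenvalue of $H_2(s)$ is at least $\gamma/2$. The path thus has gap at least $\gamma/4$.

Let $U_B$ be the continuation (d) along this path. The unitary $\Sigma_B=U_B^\dagger G_B$ fixes $\Xi$ exactly, up to a phase. The generator of $U_B$ has two terms, one localized at each end of $B$. Truncating them with Eq.~\eqref{local} gives
\begin{equation}
\|\Sigma_B-y_r\mathsf S_B\|\le C(1+r)^{-4}. \label{trunc}
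\end{equation}
Here the unitary $y_r$ acts within distance $r$ of the ends of $B$. It factorizes over the connected components of that region, each of which has at most $4r+2$ sites.

Taking the expectation in the second copy defines a positive unital map on the operators of one ring,
\begin{equation}
\Phi_B(X)=\langle\Omega|_2\,\Sigma_B^\dagger(1\otimes X)\Sigma_B\,|\Omega\rangle_2 .
\end{equation}
It describes keeping a state inside $B$ and restoring the ground state outside. Suppose $X\Omega=0$. Then $\Phi_B(X)\Omega=0$, because $\Sigma_B$ fixes $\Xi$. Moreover, for $q=2,4$,
\begin{align}
\|\Phi_B(X)\|_{j,q}&\le C\|X\|_{j,q}, \label{P1}\\
\|\Phi_B(X)-1_{j\in B}X\|&\le C(1+d)^{-q}\|X\|_{j,q}, \label{P2}
\end{align}
where $d$ is the distance from $j$ to the nearer end of $B$.

To prove these bounds, replace $X$ by its best approximation $X_r\in\mathcal A_{j,r}$ and $\Sigma_B$ by $y_r\mathsf S_B$. The error is at most $C(1+r)^{-q}\|X\|_{j,q}$. The result lies in $\mathcal A_{j,5r+2}$, which gives Eq.~\eqref{P1}. For Eq.~\eqref{P2}, we may assume $d\ge3$ and take $r=\lfloor d/3\rfloor$, so that $y_r$ commutes with $1\otimes X_r$. If $j\in B$, the result is $X_r$. Otherwise it is the number $\langle X_r\rangle_\Omega=\langle X_r-X\rangle_\Omega$, which obeys the same error bound.

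\subsection{Local observables at low energy}\label{soft}

Condition (U) implies that a state of bounded energy looks like the ground state at most sites. Precisely, fix $E$. Let $\varphi$ be any state of the ring with $\varphi(H)\le E$, and let $M$ be an interval of $m\le L$ sites. Let the $X_j$ be Hermitian, with $\langle X_j\rangle_\Omega=0$ and $\|X_j\|_{j,2}\le1$. Then, uniformly in all these choices,
\begin{equation}
\frac1m\sum_{j\in M}|\varphi(X_j)|\longrightarrow0\qquad(m\to\infty). \label{softeq}
\end{equation}

Consider any sequence of such choices with $m\to\infty$. Let $\varphi_j$ be $\varphi$ translated so that $j$ is at the origin. Replacing $\varphi$ on $M$ by the restriction of $\omega$ cannot produce a negative energy. The energy of $\varphi$ inside $M$ therefore exceeds that of $\omega$ by at most $E+C$. Every limit point of $m^{-1}\sum_{j\in M}\varphi_j$ is thus a translation-invariant minimizer, and it equals $\omega$ by (U).

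Fix a local Hermitian $O$, and keep only those $j$ for which $\varphi_j(O)>\omega(O)$. A limit point of this partial sum is a positive functional dominated by $\omega$. Since $\omega$ is pure, it is a multiple of $\omega$, and so it vanishes on $O-\omega(O)$. The same holds for the remaining $j$. Hence
\begin{equation}
\frac1m\sum_{j\in M}|\varphi_j(O)-\omega(O)|\longrightarrow0 .
\end{equation}
Apply this to a Hermitian basis of $\mathcal A_{0,r}$, approximate each $X_j$ in $\mathcal A_{j,r}$, and use the local convergence of $\Omega$ to $\omega$. The upper limit in Eq.~\eqref{softeq} is then at most $2(1+r)^{-2}$. Since $r$ is arbitrary, Eq.~\eqref{softeq} follows.

Call a family $X=(X_j)$ \emph{admissible} if every $X_j$ is Hermitian and annihilates $\Omega$. Put $\tn X=\max_j\|X_j\|_{j,2}$ and $\|X\|_\infty=\max_j\|X_j\|$. Let $\eta(X,m)$ be the least $\eta$ such that
\begin{equation}
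\pm\sum_{j\in M}X_j\le m\,\eta\,H \label{eta}
\end{equation}
for all intervals $M$ of $m$ sites. It suffices to test this inequality on vectors orthogonal to $\Omega$. We obtain
\begin{equation}
\eta(X,m)\le\frac{\|X\|_\infty}{\gamma},\qquad \eta(X,m)\le\eta_m\tn X, \label{etas}
\end{equation}
where $\eta_m\to0$ is independent of $L$.

The first bound follows from the gap. For the second, let $\tn X\le1$, fix $\theta>0$, and take a unit vector orthogonal to $\Omega$, with energy $E'\ge\gamma$. If $E'\ge1/\theta$, the expectation of the sum is at most $m\le\theta mE'$ in modulus. If $E'<1/\theta$, Eq.~\eqref{softeq} bounds it by $\theta\gamma m\le\theta mE'$ once $m$ is large.

\subsection{Stability of the gap}\label{stab}

For an admissible family, let $k(X)$ be the least $k$ with $\pm\sum_jX_j\le kH$, the sum now running over the whole ring. This is a seminorm, and $k(X)\le L\|X\|_\infty/\gamma$. Therefore
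\begin{equation}
\kappa=\sup_{\tn X\le1}k(X)
\end{equation}
is finite on each ring. We show that it is bounded independently of $L$, by bounding it in terms of itself.

Let $m$ be large, with $6m\le L$. Let $B$ run over the $L$ intervals of $3m$ sites, and let $M(B)$ be the middle third of $B$. Following Ref.~\cite{Kitaev}, write $H=\sum_j\tilde b_j$ with $\tilde b_j=\mathcal F_0(b_j)$. This family is admissible, and $\|\tilde b_j\|_{j,4}\le C$. Then
\begin{align}
\sum_B\Phi_B(H)&=3mH+\sum_jw_j,\nonumber\\
w_j&=\sum_B\big[\Phi_B(\tilde b_j)-1_{j\in B}\tilde b_j\big].
\end{align}
At most four intervals $B$ have an end at a given distance $d$ from $j$. Equations~\eqref{P1} and \eqref{P2} give $\|w_j\|\le C$ and
\begin{equation}
\operatorname{dist}(w_j,\mathcal A_{j,r})\le\sum_{d\ge0}\frac{C}{(1+\max\{d,r\})^4}\le\frac{C}{(1+r)^3}.
\end{equation}
So $w$ is admissible with $\tn w\le C_1$, and
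\begin{equation}
\sum_B\Phi_B(H)\le(3m+C_1\kappa)H. \label{sumH}
\end{equation}

Given an admissible $X$, define the admissible remainder
\begin{equation}
X'_j=X_j-\frac1m\sum_{B:\,j\in M(B)}\Phi_B(X_j).
\end{equation}
The sum has $m$ terms, and $d\ge m$ in each. By Eqs.~\eqref{P1} and \eqref{P2},
\begin{equation}
\tn{X'}\le C_2\tn X,\qquad\|X'\|_\infty\le\frac{C_2}{m^2}\tn X. \label{rem}
\end{equation}
Apply the positive map $\Phi_B$ to Eq.~\eqref{eta} with $M=M(B)$, sum over $B$, and divide by $m$. With Eq.~\eqref{sumH}, this gives
\begin{equation}
k(X)\le\eta(X,m)\,(3m+C_1\kappa)+k(X'). \label{step}
\end{equation}

We iterate Eq.~\eqref{step} on the scales $m_i=m^{i+1}$. Start from $X^{(0)}$ with $\tn{X^{(0)}}\le1$, and let $X^{(i+1)}$ be the remainder of $X^{(i)}$ at scale $m_i$. Equation~\eqref{rem} gives
\begin{equation}
\tn{X^{(i)}}\le C_2^{\,i},\qquad\|X^{(i)}\|_\infty\le(C_2/m^2)^i .
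\end{equation}
Use the second bound of Eq.~\eqref{etas} for $i=0$ and the first for $i\ge1$. Stop at the first $i$ with $6m_i>L$, where $k(X^{(i)})\le6m_i\|X^{(i)}\|_\infty/\gamma$ holds directly. For $m\ge2C_2$, we find
\begin{align}
\kappa&\le\eta_m(3m+C_1\kappa)+\sum_{i\ge1}\Big(\frac{C_2}{m^2}\Big)^{i}\frac{6m^{i+1}+C_1\kappa}{\gamma}\nonumber\\
&\le3m\eta_m+\frac{12C_2}{\gamma}+C_1\Big(\eta_m+\frac{2C_2}{\gamma m^2}\Big)\kappa .
\end{align}
Since $\eta_m\to0$, we can fix $m$, independently of $L$, so that the coefficient of $\kappa$ on the right is at most $\frac12$. On all large even rings, every admissible family therefore satisfies
\begin{equation}
\pm\sum_jX_j\le\kappa_0\tn X\,H,\qquad\kappa_0=6m\eta_m+\frac{24C_2}{\gamma}. \label{key}
\end{equation}

We can now prove Result~2. Let $H(s)=H+s\sum_jv_j$ with $\|v_j\|\le\lambda_0\le1$, and let $E(s)$ be its ground energy. Suppose its gap is at least $\gamma/4$ on $[0,s_1]$. Put $K(s)=U^\dagger[H(s)-E(s)]U$, so that $K(0)=H$ and $K(s)\Omega=0$. Equation~\eqref{flow} and the Hellmann--Feynman theorem give
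\begin{equation}
\partial_sK=\sum_jU^\dagger\big[\mathcal F_s(v_j)-\langle v_j\rangle_s\big]U .
\end{equation}
These terms form an admissible family, with norm at most $C\lambda_0$ by Eq.~\eqref{local}. For $\lambda_0\le1/(2C\kappa_0)$, Eq.~\eqref{key} yields
\begin{equation}
K(s)\ge(1-C\kappa_0\lambda_0)H\ge\tfrac12H. \label{half}
\end{equation}
The gap is thus at least $\gamma/2$ on $[0,s_1]$. On a finite ring it is continuous in $s$, so it cannot fall to $\gamma/4$ for any $s\le1$. Hence Eq.~\eqref{half} holds up to $s=1$.

Finally, let the perturbation be translation invariant, and let $\nu$ be a translation-invariant minimizer for $H(1)$. Its restriction $\nu_L$ to $L$ sites, placed on the ring, has energy $E(1)+O(1)$. By Eq.~\eqref{half}, the state $U^\dagger\nu_LU$ has bounded energy with respect to $H$. For a local Hermitian $O$ with translates $O_j$, apply Eq.~\eqref{softeq} with $m=L$ to a fixed multiple of $U^\dagger O_jU-\langle O\rangle_{\Omega(1)}$. It gives
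\begin{equation}
\nu(O)=\lim_{L\to\infty}\langle O\rangle_{\Omega(1)} .
\end{equation}
So $\nu$ is unique, and Result~2 is proved.

\subsection{Individual phases}\label{phases}

\subsubsection{Rung-singlet phase}

We compare the singlet product with two all-triplet trial states, taking $h\ge0$ by symmetry.

The first is a product of spin-1 coherent states with $\langle\boldsymbol T_j\rangle=(\mu,0,(-1)^j\sqrt{1-\mu^2})$. Its energy per rung is $(1+\alpha)\mu^2-h\mu\le-h\mu/2$.

The second is a product of the two-rung states $\cos\vartheta\,|{+-}\rangle-\sin\vartheta\,|00\rangle$ in the $T^z$ basis, with $\tan\vartheta=\alpha/3$. Its energy per two rungs is
\begin{align}
&2-\cos^2\vartheta-\cos^4\vartheta-\alpha\sin2\vartheta\nonumber\\
&\qquad\le3\sin^2\vartheta-\alpha\sin2\vartheta=-\frac{3\alpha^2}{9+\alpha^2}.
\end{align}
The lowest all-triplet energy on the ring thus obeys $E_T\le-L\delta$. Opening the ring between two factors of either trial state removes a bond of energy at least $-1$. This proves the first part of Result~1.

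On an open ladder, the singlet product can therefore be a ground state only if $\delta\le1/L$. This region shrinks to the origin as $L^{-1/2}$. For the size $N=100$ used in Ref.~\cite{source}, it already lies inside $\alpha<0.35$, $|h|<0.33$, which is smaller than the reported window. A possible cause is that DMRG can remain trapped in a sector of the conserved rung spins. A boundary pinning field shifts energies only by $O(1)$ and cannot restore the phase.

At $h=0$ we can also exclude isolated singlets. In the basis formed by the singlet and the three Cartesian triplets, the matrices $t_j$ and $iT^a_j$ are real. The inter-rung part of $-H$ is a sum of products $(iT^a_j)(iT^a_{j+1})$ with nonnegative coefficients. The Gibbs state is thus reflection positive for reflections through bonds.

The chessboard estimate~\cite{FILS} then bounds the partition function of any fixed pattern with $k$ singlets by $Q_S^{k/L}Q_T^{1-k/L}$. Here $Q_S=1$ and $Q_T$ are the partition functions of the all-singlet and all-triplet sectors. At zero temperature, the lowest energy of the pattern is therefore at least
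\begin{equation}
(1-k/L)E_T\ge E_T+k\delta . \label{chess}
\end{equation}
This completes Result~1.

\subsubsection{Haldane phase}

At $(\alpha,h)=(1,0)$ we have $\delta=3/20$. Equation~\eqref{chess} and input (a) show that the full ladder satisfies (G), with $\gamma=0.0729$. A translation-invariant minimizer restricted to a ring has excess energy $O(1)$, so by Eq.~\eqref{chess} its singlet density vanishes. It is then a minimizer of the spin-1 chain, and (b) gives (U). Hence $(1,0)\in\mathcal G$, and Result~2 shows that $\mathcal H$ is open.

Along any compact path in $\mathcal H$, the ground state of a large ring stays unique and varies continuously. Its conserved singlet number remains zero, so $C_{\rm rung}=\frac14$.

We next evaluate $Z$ at an arbitrary point of $\mathcal G$. By (U), $\omega$ is invariant under the reflection $j\mapsto1-j$. We use this reflection to identify $\mathcal K_{\rm L}$ with $\mathcal K_{\rm R}$. It is then implemented by the exchange $\Pi$ of the two factors, and
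\begin{equation}
\Pi\,\Omega_\omega=\zeta\,\Omega_\omega,\qquad\zeta=\pm1 .
\end{equation}
The sign $\zeta$ is Ogata's reflection index~\cite{Ogata}.

Factorize $\Pi=R_n\otimes\Pi_{>n}$, where $\Pi_{>n}$ exchanges the two half-lines outside $I_n$. Then $\omega(R_n)=\zeta\langle\Pi_{>n}\rangle_{\Omega_\omega}$. In the swapped vector $\Psi$ of Sec.~\ref{ent}, the first copy is in the state $\rho\otimes\rho$. There $\Pi_{>n}$ has expectation $\Tr\rho_{>n}^2$, where $\rho_{>n}$ is the density operator of the sites $j>n$. This equals $p$ by translation invariance. Equation~\eqref{outside} gives
\begin{equation}
|\omega(R_n)-\zeta p|\le2\epsilon_n/p, \label{Z}
\end{equation}
and hence $Z=\zeta\Tr\rho^2$.

This formula gives a short proof that $\zeta$ is constant on each component of $\mathcal G$, in agreement with Ref.~\cite{Ogata}. The interval $I_n$ and its complement have equal purities, which tend to $p^2$ by Eq.~\eqref{outside}. The gap is locally uniform by Result~2, so the area law (c) bounds $p$ from below locally uniformly. The convergence in Eq.~\eqref{Z} is therefore locally uniform.

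Each $\omega(R_n)$ is continuous on $\mathcal G$, because limits of minimizers are minimizers and (U) holds. Thus $Z$ is continuous and never zero, and its sign cannot change within a component.

It remains to find $\zeta$ at $(1,0)$, where we may work with the spin-1 chain. Let $g_x$ and $g_z$ implement the $\pi$ rotations on $\mathcal K_{\rm R}$, normalized by $g_a^2=1$. They anticommute by (b). So $g_y=ig_xg_z$ implements the third rotation and also squares to one. Rotation invariance gives $(g_a\otimes g_a)\Omega_\omega=\chi_a\Omega_\omega$ with $\chi_a=\pm1$. The factor $i^2$ in $g_y\otimes g_y$ implies
\begin{equation}
\chi_x\chi_y\chi_z=-1. \label{chi}
\end{equation}

Put $Y_{a,n}=\prod_{j\in I_n}e^{i\pi T^a_j}$, and repeat the derivation of Eq.~\eqref{Z} with $\Pi(g_a\otimes g_a)$ in place of $\Pi$. The factor of $g_a$ acting on $j>n$ commutes with $\rho_{>n}$ and squares to one. The outer expectation is therefore again $p$, and
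\begin{equation}
\lim_{n\to\infty}\omega(R_nY_{a,n})=\zeta\chi_a\,p. \label{twist}
\end{equation}

The left side is nonnegative. Indeed, after a $\pi$ rotation of the even sites about $z$, the ring ground state has nonnegative amplitudes in the $T^z$ basis by the Marshall sign rule~\cite{LM}. The permutation matrix $R_n$ has a nonnegative expectation in the rotated state. Since $R_n$ exchanges even and odd sites, undoing the rotation turns it into $R_nY_{z,n}$. Isotropy gives the same conclusion for $x$ and $y$.

Consequently $\zeta\chi_a=1$ for all three axes. Multiplying these relations and using Eq.~\eqref{chi} gives $\zeta=-1$.

Throughout $\mathcal H$, the vector $\Omega_\omega$ is thus antisymmetric under exchange of its two halves. The nonzero singular values of an antisymmetric Hilbert--Schmidt matrix come in pairs. No eigenvalue of $\rho$ can then exceed $\frac12$, so $S_{\rm leg}\ge\ln2$. This proves Eq.~\eqref{main}. Spin-rotation symmetry was used only at the point $(1,0)$.

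\subsubsection{Ordered ferromagnetic phase}

At $\alpha=1$ and $h=4$, the Hamiltonian is the sum of the terms
\begin{equation}
\boldsymbol T_j\cdot\boldsymbol T_{j+1}+\tfrac12(t_j+t_{j+1})-2(T^x_j+T^x_{j+1}).
\end{equation}
For two triplets with total spin $2$, $1$, $0$, the minima are $-2$, $-2$, $-1$. With one or two singlets they are $-\frac32$ and $0$. The fully polarized state attains $-2$ on every bond. For $h>4$ we therefore have
\begin{equation}
H-E_0\ge(h-4)\sum_j(1-T^x_j),
\end{equation}
where $E_0$ is the energy of the polarized state. This implies (G) and (U).

The polarized product state has $Z=1$, so $Z>0$ on its whole component. Every path from $\mathcal H$ to this component contains a point where (G) or (U) fails. This completes Result~3.

\subsubsection{XY-polarized phase}

We add one consequence of a known exact solution. Replacing a rung singlet by the triplet with $T^x=1$ changes the energy by at most $1+2\alpha-h$. For $h>2\alpha+1$, ground states thus contain no singlets. For $\alpha>1$ this range includes the curve
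\begin{equation}
h_f=\sqrt{8\alpha(\alpha+1)}=\sqrt{(3\alpha+1)^2-(\alpha-1)^2}.
\end{equation}
Kurmann, Thomas and M\"uller~\cite{KTM} showed that on this curve the spin-1 chain has two product ground states, with
\begin{equation}
\langle\boldsymbol T_j\rangle=\Big(\sqrt{\tfrac{\alpha+1}{2\alpha}},\ \pm(-1)^j\sqrt{\tfrac{\alpha-1}{2\alpha}},\ 0\Big).
\end{equation}
They are therefore ground states of the ladder too. Since $h_f<3\alpha+1$, the curve lies inside phase VI of Ref.~\cite{source}. At least on this curve, that phase has N\'eel order along $y$, which the $x$ and $z$ magnetizations cannot detect.

\section{Conclusions}\label{concl}

We have settled the thermodynamic status of two of the six phases proposed for the frustrated ladder. The rung-singlet region shrinks to the single point $\alpha=h=0$. The Haldane-like regime contains an open gapped phase with an evenly degenerate entanglement spectrum. The bound $S_{\rm leg}\ge\ln2$, consistent with the DMRG data, is enforced there by bond inversion. The sign of $Z$ separates this phase from the polarized one.

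The stability criterion uses only (G) and (U). It therefore also shows that the Haldane gap of the spin-1 Heisenberg chain survives any sufficiently weak finite-range perturbation, including random fields and Dzyaloshinskii--Moriya couplings. Results~1 and 2 need no numerical input. Result~3 depends on the computer-assisted theorems quoted in (a) and (b).

Several questions remain open. The proof of Eq.~\eqref{softeq} uses compactness, so we obtain no numerical radius for the disk in $\mathcal H$ and do not locate its boundary. We have not proved the central charges found in Ref.~\cite{source}. Nor have we excluded mixed singlet--triplet ground states everywhere in the range $0<|h|\le2\alpha+1$.

\end{document}
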